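\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Curl}{\nabla\times}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An Isotropic Scatterer Is Invisible from at Most Finitely Many Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:}
A bounded scatterer can be exactly invisible to a plane wave. The uniqueness
theorems of inverse scattering show that a nontrivial isotropic scatterer
cannot be invisible from all directions. In three dimensions this leaves open
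whether it can be invisible from infinitely many, for instance from a circle
of directions. We prove that it cannot. At a fixed frequency, a nonzero
bounded potential with compact support in $\R^n$ has only finitely many
directions of invisibility. The same holds for isotropic $C^{1,1}$ media in
Maxwell's equations and, up to gauge, for acoustic media with variable density
and for passive magnetic Schr\"odinger operators in $\R^3$. The magnetic
statement fails in dimensions $n\ge4$.

\tableofcontents

\section{Introduction}

We study the set of directions from which a bounded scatterer can be
illuminated without producing a scattered wave. Let $n\ge 2$, $k>0$ and
$D=-i\nabla$. We consider operators of the form
\begin{equation}\label{eq:L}
L=-\Delta+2W\cdot D+V,\qquad W\in C(\R^n,\C^n),\quad V\in L^\infty(\R^n,\C),
\end{equation}
where $W$ and $V$ are supported in a ball $B=\{|x|<R\}$. The dot product on
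$\C^n$ is always the bilinear one.

A scattering solution with incident direction $\omega\in S^{n-1}$ is a function
$u\in H^2_{loc}(\R^n)$ such that $(L-k^2)u=0$ and $u-e^{ik\omega\cdot x}$ is
outgoing. We call $\omega$ an \emph{invisible direction} if there is such a
solution whose far field pattern is identically zero. By Rellich's lemma, see
\cite{CK}, this is the same as asking for a solution of
\begin{equation}\label{eq:invisible}
(L-k^2)u=0\ \text{ in }\R^n,\qquad u=e^{ik\omega\cdot x}\ \text{ in }\R^n\setminus B.
\end{equation}

Our first result concerns the Schr\"odinger equation. At a fixed frequency this
includes the Helmholtz equation with any bounded refractive index.

\begin{thm}\label{thm:potential}
Let $L=-\Delta+q$, where $q\in L^\infty(\R^n,\C)$ is compactly supported and
$q\ne0$. Then for every $k>0$ there are only finitely many invisible
directions. Moreover, the set of all wave vectors $k\omega$ for which
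\eqref{eq:invisible} has a solution has no accumulation point in $\R^n$.
\end{thm}

Next consider the Maxwell system
\begin{equation}\label{eq:maxwell}
\Curl E=ik\mu H,\qquad \Curl H=-ik\varepsilon E\qquad\text{in }\R^3.
\end{equation}
A plane wave is a pair $(p,\omega\times p)e^{ik\omega\cdot x}$ with
$p\in\C^3\setminus\{0\}$ and $\omega\cdot p=0$. It is \emph{circularly
polarized} if $i\omega\times p=\pm p$. We say that it is \emph{not scattered}
if it agrees outside $B$ with an $L^2_{loc}$ solution of \eqref{eq:maxwell}.
Again by Rellich's lemma, this means that the far field vanishes.

\begin{thm}\label{thm:maxwell}
Let $\varepsilon,\mu\in C^{1,1}(\R^3,\C\setminus\{0\})$ be equal to $1$ outside
$B$, and fix $k>0$. If for infinitely many directions $\omega$ some circularly
polarized plane wave with direction $\omega$ is not scattered, then
$\varepsilon=\mu=1$. In particular, a nontrivial medium has only finitely many
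directions from which it is invisible to all polarizations.
\end{thm}

For the general operator \eqref{eq:L} there are two obstructions to such a
result. One is gauge invariance: if $\Phi\in C_0^\infty(B)$, then
$e^{\Phi}(-\Delta)e^{-\Phi}$ is invisible from every direction. The other is
that the plane wave itself solves \eqref{eq:invisible} whenever
$2k\omega\cdot W+V=0$, and this is an affine condition on $\omega$. The next
theorem shows that every infinite family of invisible directions comes from a
combination of the two.

Let $Z$ be the set of all $\zeta\in\C^n$ for which there is a function
$u_\zeta\in H^2_{loc}(\R^n)$ with
\[
(L-\zeta\cdot\zeta)u_\zeta=0\ \text{ in }\R^n,\qquad
u_\zeta=e^{i\zeta\cdot x}\ \text{ in }\R^n\setminus B.
\]
We will see that $u_\zeta$ is unique.

\begin{thm}\label{thm:structure}
Let $L$ be as in \eqref{eq:L}. Then $Z$ is the union of a set without
accumulation points in $\C^n$ and finitely many complex affine subspaces of
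positive dimension. For each of these subspaces $\Lambda$ there is a continuous
function $\Phi$, vanishing outside $B$, such that
\[
u_\zeta=e^{\Phi+i\zeta\cdot x}\qquad\text{for all }\zeta\in\Lambda.
\]
\end{thm}

\begin{cor}\label{cor:physical}
Fix $k>0$.
\begin{enumerate}
\item[(i)] Let $n\in\{2,3\}$ and $L=(D+A)^2+q$, where
$A\in W^{1,\infty}(\R^n,\R^n)$ and $q\in L^\infty(\R^n,\C)$ are compactly
supported and $\Im q\le0$. If there are infinitely many invisible directions,
then $q=0$ and $A=\nabla\varphi$ with $\varphi$ compactly supported.

\item[(ii)] Let $n\ge2$ and consider the acoustic equation
$\rho\,\nabla\cdot(\rho^{-1}\nabla u)+k^2\kappa u=0$, where
$0<\rho\in C^1(\R^n)$ and $\kappa\in L^\infty(\R^n,\C)$ equal $1$ outside a
compact set. If there are infinitely many invisible directions, then
$\Delta\rho^{-1/2}=k^2(\kappa-1)\rho^{-1/2}$, and every direction is invisible.
\end{enumerate}
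\end{cor}

Neither the restriction on the dimension nor the sign condition can be removed
from (i), see Remark \ref{rem:examples}. None of the results requires the
scatterer to be weak, or its support to have any regularity. We do not
determine which finite sets of directions occur, and we do not claim that two
nontrivial media with the same data for infinitely many directions coincide. We
also leave open whether circular polarization can be replaced in Theorem
\ref{thm:maxwell} by one arbitrary polarization for each direction.

The question of how many invisible directions a scatterer can have goes back to
Devaney \cite{Dev}. He showed that in the Born approximation any finite number
is possible, and Wolf and Habashy \cite{WH} showed that invisibility from all
directions is not. Devaney's construction was recently revisited by Abney and
Gbur \cite{AG}. For the exact equation, one invisible direction is easily
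arranged. One takes a smooth function $a$ without zeros, equal to $1$ outside
$B$, and sets $q=(\Delta a+2ik\omega\cdot\nabla a)/a$, as in Hurwitz and Gbur
\cite{HG}. Bonnet-Ben Dhia, Chesnel and Nazarov \cite{BCN} constructed lossless
media whose far field vanishes for finitely many incident and observation
directions.

Exact invisibility from all directions is excluded by the uniqueness theorems
at fixed energy. For potentials these are due to Nachman \cite{Na}, Novikov
\cite{No} and Ramm \cite{Ra} when $n\ge3$, see also Sylvester and Uhlmann
\cite{SU}, and to Bukhgeim \cite{Bu} when $n=2$. Magnetic operators were
treated by Nakamura, Sun and Uhlmann \cite{NSU} and by Eskin and Ralston
\cite{ER}. Maxwell's equations were treated by Colton and P\"aiv\"arinta
\cite{CP} and by Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. The far field is
analytic in $\omega$, so these theorems imply that the invisible directions of
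a nontrivial scatterer form a proper analytic subset of the sphere. This gives
finiteness when $n=2$. When $n\ge3$ it does not exclude curves, and to our
knowledge no stronger general restriction was known.

For a fixed direction and varying frequency, Bayliss, Li and Morawetz
\cite{BLM} showed that the zero potential is determined by its data. Vogelius
and Xiao \cite{VX} proved that there are only finitely many non-scattering wave
numbers, under geometric assumptions on the medium. We refer to \cite{CV} for a
recent survey of non-scattering phenomena. The situation is different without
compact support: see the transparent potentials of Grinevich and Novikov
\cite{GN}, and the media of Loran and Mostafazadeh \cite{LM}, which are
invisible from a continuum of directions.

Curves of directions are natural in applications, since they arise whenever an
object is rotated about one axis in a fixed beam. Our results say that no
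bounded isotropic medium of the above kinds can stay hidden during such a
rotation, however small the angle, unless it is trivial up to gauge.

The idea of the proof is as follows. Infinitely many invisible directions give
an unbounded complex analytic set of wave vectors. On this set the solutions
$u_\zeta$ are complex geometric optics solutions whose remainders have compact
support. A Carleman estimate shows that the remainders are holomorphic in
$\zeta$, without poles. We prove that they have only finitely many limits at
infinity, and the maximum principle then makes them constant. Liouville type
arguments in the spectral parameter are familiar from the $\ov\partial$-method
\cite{BC,HN}. The transport equation and its solution by the Cauchy transform
come from the magnetic inverse problem \cite{Sun,ER}, the convexification of
Carleman weights from \cite{KSU,DKSU}, and the reduction of
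\eqref{eq:maxwell} to a Schr\"odinger system from \cite{CP,OS}.

Section 2 treats the scalar equations. The holomorphic families are constructed
in Subsection 2.1, and their limits are studied in Subsections 2.2 and 2.3.
Subsection 2.4 contains the conclusions about the coefficients. Section 3 treats
Maxwell's equations, where the polarization requires an additional argument.
The Carleman estimate and the facts we use about analytic sets are in the
appendix.

\section{The scalar problem: Proof of Theorems \ref{thm:potential} and \ref{thm:structure}}

Throughout, $\|\cdot\|$ is the $L^2$ norm and $X=H^2_0(B,\C^N)$. Functions in
$X$ are extended by zero, so that $X$ consists of the functions in
$H^2(\R^n,\C^N)$ that vanish outside $B$. We need $N=1$ in this section and
$N=6$ in the next.

\subsection{Holomorphic families of solutions}

We begin with a general system
\begin{equation}\label{eq:P}
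P=-\Delta+\sum_{j=1}^n b_jD_j+b_0,\qquad b_j\in L^\infty(B,\C^{N\times N}).
\end{equation}
For $\zeta\in\C^n$ set
\[
P_\zeta=e^{-i\zeta\cdot x}(P-\zeta\cdot\zeta)e^{i\zeta\cdot x}
=P+2\zeta\cdot D+\sum_{j=1}^n\zeta_jb_j .
\]

\begin{prop}\label{prop:estimate}
There is a constant $C$ such that for all $\zeta\in\C^n$ and $r\in X$,
\begin{equation}\label{eq:estimate}
(1+|\zeta|)\|r\|+\|\nabla r\|\le C\|P_\zeta r\|.
\end{equation}
\end{prop}

The proof is given in Subsection \ref{sec:carleman}. It is important that
\eqref{eq:estimate} holds for every $\zeta$, and not only for large ones.

\begin{lem}\label{lem:holomorphic}
Let $f:\C^n\to L^2(B,\C^N)$ be holomorphic. The set of $\zeta$ for which
$P_\zeta r=f(\zeta)$ has a solution $r\in X$ is a closed analytic subset of
$\C^n$. On this set the solution is unique and depends holomorphically on
$\zeta$.
\end{lem}

\begin{proof}
Fix any $\zeta_0\in\C^n$. By \eqref{eq:estimate} and the definition of
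$P_{\zeta_0}$, the norm $\|P_{\zeta_0}r\|$ also controls $\|\Delta r\|$. Thus
$P_{\zeta_0}:X\to L^2(B,\C^N)$ is bounded below. As an operator between Hilbert
spaces it therefore has a bounded left inverse $G_0$. For $\zeta$ near
$\zeta_0$,
\[
G(\zeta)=(G_0P_\zeta)^{-1}G_0
\]
is a holomorphic family of left inverses of $P_\zeta$. The only possible
solution is $r=G(\zeta)f(\zeta)$, and it is a solution exactly when
\[
P_\zeta G(\zeta)f(\zeta)-f(\zeta)=0 .
\]
Pairing with the elements of $L^2(B,\C^N)$, we see that this condition defines
the common zero set of a family of holomorphic functions near $\zeta_0$.
\end{proof}

\subsection{The transport equation}

As $\zeta\to\infty$, the equation for the amplitude degenerates to a first
order equation. The following lemma is the main point of the proof. It says
that this equation has only finitely many compactly supported solutions, even
when the limiting direction $\nu$ is allowed to vary.

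\begin{lem}\label{lem:finite}
Let $f_1,\dots,f_n\in L^2(\R^n,\C^N)$ have compact support. There are only
finitely many compactly supported $\Phi\in L^2(\R^n,\C^N)$ which satisfy
\begin{equation}\label{eq:transport}
\nu\cdot D\Phi=\sum_{j=1}^n\nu_jf_j
\end{equation}
for some $\nu\in\C^n\setminus\{0\}$.
\end{lem}

\begin{proof}
Expand the Fourier transforms in homogeneous polynomials,
$\hat f_j(\eta)=\sum_{l\ge0}F_{j,l}(\eta)$. Let $\mathcal E$ be the set of
points $[\nu]\in\C\mathbb P^{n-1}$ such that $\nu\cdot\eta$ divides
$\sum_j\nu_jF_{j,l}(\eta)$ for every $l$. For $[\nu]\in\mathcal E$ denote the
quotient by $R_l([\nu])$. It is a polynomial in $\eta$ and does not depend on
the representative $\nu$.

In the chart $\nu_1=1$ the polynomial $\nu\cdot\eta$ is monic in $\eta_1$.
Division by it gives a quotient and a remainder whose coefficients are
polynomials in $\nu_2,\dots,\nu_n$. The other charts are similar. Hence
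$\mathcal E$ is a closed analytic subset of $\C\mathbb P^{n-1}$, and the
coefficients of each $R_l$ are holomorphic on $\mathcal E$. Since $\mathcal E$
is compact, it has finitely many irreducible components. On each component all
the $R_l$ are constant, by the maximum principle.

If $\Phi$ has compact support and satisfies \eqref{eq:transport}, then
$\hat\Phi$ is entire and $(\nu\cdot\eta)\hat\Phi=\sum_j\nu_j\hat f_j$.
Comparing Taylor series, we find that $[\nu]\in\mathcal E$ and
$\hat\Phi=\sum_lR_l([\nu])$. So each component of $\mathcal E$ gives at most
one $\Phi$.
\end{proof}

To apply this to amplitudes we have to take a logarithm.

\begin{lem}\label{lem:log}
Let $\nu\in\C^n\setminus\{0\}$, and let $b$ be continuous and supported in $B$.
Suppose that $a\in L^2_{loc}(\R^n)$ equals $1$ outside $B$ and that
$\nu\cdot Da=ba$. Then $a=e^\Phi$, where $\Phi$ is continuous, vanishes outside
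$B$ and satisfies $\nu\cdot D\Phi=b$.
\end{lem}

\begin{proof}
Suppose first that $\Re\nu$ and $\Im\nu$ are linearly independent. Choose
linear coordinates $(z,x'')\in\C\times\R^{n-2}$ in which
$\nu\cdot D=\partial_{\bar z}$, and put
\[
\Phi(z,x'')=\frac1\pi\int_{\C}\frac{b(z-z',x'')}{z'}\,d^2z' .
\]
This function is continuous, solves $\partial_{\bar z}\Phi=b$, and tends to $0$
as $z\to\infty$. For almost every $x''$, the function $a(\cdot,x'')$ is locally
square integrable and solves $\partial_{\bar z}a=ba$ in the plane. By
ellipticity both $a(\cdot,x'')$ and $\Phi(\cdot,x'')$ belong to
$H^1_{loc}(\C)$. The product rule shows that $ae^{-\Phi}$ is entire in $z$. It
tends to $1$ at infinity, so $a=e^\Phi$.

If $\Re\nu$ and $\Im\nu$ are dependent, then after a rotation
$\nu\cdot D=c\,\partial_1$ with $c\ne0$. Put
$\Phi(x)=c^{-1}\int_{-\infty}^{x_1}b(t,x')\,dt$. This is again continuous. The
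function $ae^{-\Phi}$ is independent of $x_1$ and equals $1$ for $x_1<-R$, so
$a=e^\Phi$.

In both cases $\Phi$ takes values in $2\pi i\mathbb Z$ on $\R^n\setminus B$.
This set is connected, so $\Phi$ is constant there. The behaviour of $\Phi$ at
infinity shows that the constant is zero.
\end{proof}

\subsection{The amplitudes at infinity}

We now take $P=L$, so that $L_\zeta=L+2\zeta\cdot(D+W)$. For $\zeta\in Z$ write
\[
u_\zeta=e^{i\zeta\cdot x}a_\zeta,\qquad a_\zeta=1+r_\zeta,\qquad r_\zeta\in X.
\]
The equation for $u_\zeta$ becomes
\begin{equation}\label{eq:amplitude}
La_\zeta+2\zeta\cdot(D+W)a_\zeta=0,
\end{equation}
or equivalently $L_\zeta r_\zeta=-V-2\zeta\cdot W$. By Lemma
\ref{lem:holomorphic}, $Z$ is a closed analytic subset of $\C^n$, and $r_\zeta$
is unique and holomorphic on $Z$. By \eqref{eq:estimate},
\begin{equation}\label{eq:bounds}
\|r_\zeta\|\le C,\qquad \|\nabla r_\zeta\|\le C(1+|\zeta|).
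\end{equation}

Let $\mathcal F$ be the set of continuous functions $\Phi$ which vanish outside
$B$ and satisfy $\nu\cdot D\Phi=-\nu\cdot W$ for some $\nu\neq0$. It is finite
by Lemma \ref{lem:finite}.

\begin{lem}\label{lem:limits}
Every sequence $\zeta_j\in Z$ with $|\zeta_j|\to\infty$ has a subsequence along
which $r_{\zeta_j}$ converges weakly in $L^2$ to $e^\Phi-1$ for some
$\Phi\in\mathcal F$.
\end{lem}

\begin{proof}
By \eqref{eq:bounds} we may assume that $\zeta_j/|\zeta_j|\to\nu$ and that
$r_{\zeta_j}\rightharpoonup r$ in $L^2$. The functions
$|\zeta_j|^{-1}\nabla r_{\zeta_j}$ are bounded in $L^2$ and tend to zero as
distributions. Hence they tend to zero weakly in $L^2$, and so does
$|\zeta_j|^{-1}W\cdot Dr_{\zeta_j}$. It follows that
$|\zeta_j|^{-1}La_{\zeta_j}\to0$ as distributions. Dividing
\eqref{eq:amplitude} by $|\zeta_j|$ and passing to the limit, we get
\[
\nu\cdot(D+W)(1+r)=0 .
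\]
Now apply Lemma \ref{lem:log} with $b=-\nu\cdot W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The irreducible components of $Z$ form a locally finite family. In particular
the components of dimension zero have no accumulation point.

Let $Z_0$ be a component of positive dimension, and let $\ell$ be a bounded
linear functional on $L^2(B)$. By Lemma \ref{lem:limits}, the holomorphic
function $\ell(r_\zeta)$ satisfies the hypothesis of Lemma \ref{lem:maximum} in
the appendix. It is therefore constant on $Z_0$. Since $\ell$ is arbitrary,
$a_\zeta$ is equal to a fixed function $a\in1+X$ on $Z_0$. Since $Z_0$ is
unbounded, Lemma \ref{lem:limits} gives $a=e^\Phi$ with $\Phi\in\mathcal F$.

The set
\[
\Lambda_a=\{\zeta\in\C^n : La+2\zeta\cdot(D+W)a=0\}
\]
is a complex affine subspace, and $Z_0\subset\Lambda_a\subset Z$. By
uniqueness, $a_\zeta=a$ for all $\zeta\in\Lambda_a$. Only finitely many such
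subspaces occur, because $\mathcal F$ is finite.
\end{proof}

\subsection{Determining the coefficients}

It remains to see what an amplitude that does not depend on $\zeta$ says about
the operator. If $\zeta,\zeta'\in\Lambda_a$, then subtracting the two equations
gives
\begin{equation}\label{eq:difference}
(\zeta-\zeta')\cdot(D+W)a=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
Here $W=0$ and $V=q$. Suppose that $Z$ contains a subspace $\Lambda_a$ of
positive dimension. By \eqref{eq:difference} we have $v\cdot D(a-1)=0$ for some
$v\in\C^n\setminus\{0\}$. Taking the Fourier transform of the compactly
supported function $a-1$, we find that $a=1$. Then \eqref{eq:amplitude} reads
$q=0$, a contradiction. So $Z$ has no accumulation point, and its intersection
with the compact set $kS^{n-1}$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:physical}]
Both equations have the form $(L-k^2)u=0$ with $L$ as in \eqref{eq:L}. In (i)
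we have $W=A$ and $V=|A|^2-i\nabla\cdot A+q$. In (ii) we have
$W=\frac i2\nabla\log\rho$ and $V=k^2(1-\kappa)$. By Theorem
\ref{thm:structure}, one subspace $\Lambda_a$, with $a=e^\Phi$, contains
$k\omega_1,k\omega_2,k\omega_3$ for three distinct directions $\omega_j$. Put
$v=\omega_1-\omega_2$.

\emph{(i).} Since $v$ and $A$ are real, \eqref{eq:difference} gives
$v\cdot\nabla|a|^2=0$. Thus $|a|=1$ and $\Phi=-i\varphi$ with $\varphi$ real.
We have $\nabla\varphi=i\bar a\nabla a\in H^1$, because $a\in1+X$ and $n\le3$.
In terms of $\tilde A=A-\nabla\varphi$, equation \eqref{eq:amplitude} becomes
\begin{equation}\label{eq:gauged}
-i\nabla\cdot\tilde A+|\tilde A|^2+2k\omega_j\cdot\tilde A+q=0,\qquad j=1,2,3.
\end{equation}
Hence $\tilde A$ is orthogonal to $\omega_1-\omega_2$ and to
$\omega_1-\omega_3$. These vectors are independent, since three points of a
sphere are never collinear. If $n=2$, it follows that $\tilde A=0$. If $n=3$,
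we may rotate so that $\tilde A=(0,0,f)$. The imaginary part of
\eqref{eq:gauged} then gives $\partial_3f=\Im q\le0$. So $f$ is monotone in
$x_3$ and compactly supported, and therefore zero. In both cases
$A=\nabla\varphi$, and \eqref{eq:gauged} gives $q=0$.

\emph{(ii).} Now $(D+W)a=\rho^{1/2}D(\rho^{-1/2}a)$. By \eqref{eq:difference}
the function $\rho^{-1/2}a$ is constant along $v$, so $a=\rho^{1/2}$. Then
$(D+W)a=0$, and \eqref{eq:amplitude} gives $La=0$. Therefore $\Lambda_a=\C^n$.
The equation $L\rho^{1/2}=0$ is the stated relation between $\rho$ and
$\kappa$.
\end{proof}

\begin{rem}\label{rem:examples}
Let $f\in C_0^\infty(B,\R)$ be nonzero. For $n\ge4$ take
\[
A=(0,\dots,0,\partial_nf,-\partial_{n-1}f),\qquad q=-|A|^2 .
\]
Then $\nabla\cdot A=0$ and $q$ is real and nonzero. The function
$e^{ik\omega\cdot x}$ solves $((D+A)^2+q-k^2)u=0$ whenever
$\omega_{n-1}=\omega_n=0$. For $n=3$ take $A=(0,0,f)$ and
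$q=-f^2+i\partial_3f$. Then $\Im q$ changes sign, and the whole circle
$\omega_3=0$ is invisible.
\end{rem}

\section{The Maxwell system: Proof of Theorem \ref{thm:maxwell}}

The new difficulty is that the polarization varies with the direction. In
general it has no holomorphic normalization that keeps the remainder bounded.
We therefore apply the maximum principle to a product of the remainders at
$\zeta$ and $\bar\zeta$, which does not depend on any normalization.

Passing to a subset, we may assume that there are a sign $\sigma\in\{1,-1\}$
and an infinite set $I\subset S^2$ such that the plane waves with $\omega\in I$
and $i\omega\times p=\sigma p$ are not scattered. For these waves
$(p,\omega\times p)=Jp$, where
\[
J:\C^3\to\C^6,\qquad Jp=(p,-i\sigma p).
\]

\subsection{Reduction to a Schr\"odinger system}

We first put the equations into the form \eqref{eq:P}, without first order
terms. Write $\varepsilon=e^{2\alpha}$ and $\mu=e^{2\beta}$, where
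$\alpha,\beta\in C^{1,1}(\R^3,\C)$ vanish outside $B$. This is possible since
$\R^3$ is simply connected and $\R^3\setminus B$ is connected. Set
$m=e^{\alpha+\beta}$ and $F=(F_1,F_2)=(e^\alpha E,e^\beta H)$. Equations
\eqref{eq:maxwell} and their divergences give
\begin{equation}\label{eq:first}
\begin{aligned}
\Curl F_1&=\nabla\alpha\times F_1+ikmF_2, &\qquad \nabla\cdot F_1&=-\nabla\alpha\cdot F_1,\\
\Curl F_2&=\nabla\beta\times F_2-ikmF_1, &\qquad \nabla\cdot F_2&=-\nabla\beta\cdot F_2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:reduction}
There is a matrix $Q\in L^\infty(\R^3,\C^{6\times6})$, vanishing outside $B$,
such that every $L^2_{loc}$ solution of \eqref{eq:first} belongs to
$H^2_{loc}$ and satisfies $(-\Delta+Q-k^2)F=0$.
\end{lem}

\begin{proof}
The coefficients in \eqref{eq:first} are Lipschitz. Using twice the ellipticity
of the divergence and curl, we get $F\in H^2_{loc}$. With $g=\nabla\alpha$ we
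have
\[
-\Delta F_1=\Curl(g\times F_1)+\nabla(g\cdot F_1)+ik\Curl(mF_2).
\]
Since $\Curl g=0$, the sum of the first two terms on the right is
\[
g\,(\nabla\cdot F_1)+g\times(\Curl F_1)+2(F_1\cdot\nabla)g-(\nabla\cdot g)F_1 .
\]
Thus derivatives of $F$ enter only through divergences and curls, and
\eqref{eq:first} eliminates them. The same holds for $F_2$. Outside $B$ the
resulting system is $-\Delta F=k^2F$.
\end{proof}

For the rest of this section $P=-\Delta+Q$. If $\omega\in I$ and
$i\omega\times p=\sigma p$, then the total field has the form
\begin{equation}\label{eq:total}
F=e^{ik\omega\cdot x}(Jp+s),\qquad s\in X,\qquad P_{k\omega}s=-QJp .
\end{equation}

\subsection{A remainder common to infinitely many directions}

This subsection establishes the analogue of Theorem \ref{thm:structure}.

\begin{prop}\label{prop:common}
There are an infinite set $I_0\subset I$ and unit vectors $p_\omega$ with
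$i\omega\times p_\omega=\sigma p_\omega$, for $\omega\in I_0$, such that the
remainder $s$ in \eqref{eq:total} with $p=p_\omega$ is the same for all
$\omega\in I_0$.
\end{prop}

\begin{proof}
Let $K_\zeta$ be the matrix of the map $p\mapsto i\zeta\times p$. Then
\[
K_\zeta^*=K_{\bar\zeta},\qquad K_\zeta^2=(\zeta\cdot\zeta)\,\mathrm{Id}-\zeta\zeta^T .
\]
If $\zeta\cdot\zeta=k^2$, the eigenvalues of $K_\zeta$ are $0$ and $\pm k$. So
\[
\Pi(\zeta)=\frac{1}{2k^2}K_\zeta(K_\zeta+\sigma k)
\]
is a projection of rank one onto the eigenspace of $\sigma k$, and
$\Pi(\zeta)^*=\Pi(\bar\zeta)$.

Let $Y_1$ be the set of $\zeta\in\C^3$ with $\zeta\cdot\zeta=k^2$ for which
there is a linear map $S(\zeta):\C^3\to X$ satisfying
\begin{equation}\label{eq:S}
P_\zeta S(\zeta)=-QJ\,\Pi(\zeta).
\end{equation}
Apply Lemma \ref{lem:holomorphic} to the three columns of this equation. It
shows that $Y_1$ is a closed analytic set, on which $S$ is unique and
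holomorphic. Uniqueness gives $S(\zeta)=S(\zeta)\Pi(\zeta)$, and
\eqref{eq:estimate} gives
\begin{equation}\label{eq:Sbound}
\|S(\zeta)p\|\le C|p|/|\zeta|\qquad\text{if }\ \Pi(\zeta)p=p .
\end{equation}
The set $Y=\{\zeta\in Y_1:\bar\zeta\in Y_1\}$ is also closed and analytic. By
\eqref{eq:total} it contains $kI$, and $s=S(k\omega)p$.

Let $\ell$ be a bounded linear functional on $L^2(B,\C^6)$. Regard
$\lambda(\zeta)=\ell\circ S(\zeta)$ as a row vector, and define
\[
t(\zeta)=\lambda(\zeta)\lambda(\bar\zeta)^*
=\lambda(\zeta)\Pi(\zeta)\lambda(\bar\zeta)^*,\qquad\zeta\in Y .
\]
This is a holomorphic function on $Y$. Since $\Pi(\zeta)$ has rank one, we can
write $\Pi(\zeta)=\gamma\,p\,\tilde p^{\,*}$. Here $\gamma>0$, and $p$ and
$\tilde p$ are unit vectors in the ranges of $\Pi(\zeta)$ and $\Pi(\bar\zeta)$
respectively. Then
\begin{equation}\label{eq:t}
t(\zeta)=\gamma\;\ell\big(S(\zeta)p\big)\;\ov{\ell\big(S(\bar\zeta)\tilde p\big)} .
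\end{equation}

We claim that $t$ satisfies the hypothesis of Lemma \ref{lem:maximum}. Let
$\zeta\to\infty$ along a sequence in $Y$. We pass to subsequences without
further mention. We have $\zeta/|\zeta|\to\nu$ with $|\nu|=1$ and
$\nu\cdot\nu=0$, and so
\[
|\zeta|^{-2}\,\Pi(\zeta)\to-\frac{\nu\nu^T}{2k^2}.
\]
It follows that $\gamma/|\zeta|^2\to1/(2k^2)$. After multiplying $p$ and
$\tilde p$ by a common factor of modulus one, we also have $p\to\nu$ and
$\tilde p\to-\bar\nu$. By \eqref{eq:Sbound} there are weak $L^2$ limits
\[
|\zeta|\,S(\zeta)p\rightharpoonup\Phi,\qquad
|\zeta|\,S(\bar\zeta)\tilde p\rightharpoonup-\tilde\Phi ,
\]
both supported in $\ov B$. Equation \eqref{eq:S} says that
\[
(-\Delta+Q)S(\zeta)p+2\zeta\cdot D\,S(\zeta)p=-QJp .
\]
The first term tends to zero as a distribution, by \eqref{eq:Sbound}. The same
argument applies at $\bar\zeta$, and we obtain
\[
2\nu\cdot D\Phi=-QJ\nu,\qquad 2\bar\nu\cdot D\tilde\Phi=-QJ\bar\nu .
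\]
Apply Lemma \ref{lem:finite}, with $f_j$ equal to the $j$th column of
$-\frac12QJ$. It shows that $\Phi$ and $\tilde\Phi$ belong to a finite set that
does not depend on the sequence. By \eqref{eq:t},
\[
t(\zeta)\to-\frac{1}{2k^2}\,\ell(\Phi)\,\ov{\ell(\tilde\Phi)},
\]
which proves the claim. Hence, for every $\ell$, the function $t$ is constant
on each irreducible component of $Y$.

Only finitely many components of $Y$ meet the compact set $kS^2$. One of them
therefore contains $kI_0$ for an infinite set $I_0\subset I$. For
$\omega\in I_0$ the projection $\Pi(k\omega)$ is orthogonal. Let $p_\omega$ be
a unit vector in its range, and put $s_\omega=S(k\omega)p_\omega$. Then
$t(k\omega)=|\ell(s_\omega)|^2$. Thus $|\ell(s_\omega)|$ is independent of
$\omega\in I_0$ for every $\ell$. The vectors $s_\omega$ consequently have the
same annihilator and the same norm, so they agree up to factors of modulus one.
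We absorb these factors into $p_\omega$.
\end{proof}

\subsection{Determining the permittivity and permeability}

We finish the proof by showing that the common remainder $s=(s_1,s_2)$ solves a
homogeneous elliptic system.

Let $\omega\in I_0$, $\zeta=k\omega$ and $p=p_\omega$. From
$i\zeta\times p=\sigma kp$ we get
\begin{equation}\label{eq:pol}
p\cdot p=0,\qquad \zeta\cdot p=0,\qquad p\times\zeta=i\sigma kp .
\end{equation}
Different directions give non-proportional vectors $p_\omega$. Otherwise
$(\omega-\omega')\times p=0$, so $p$ would be a multiple of a real vector,
contradicting $p\cdot p=0$. Three distinct points of the nondegenerate conic
$p\cdot p=0$ in $\C\mathbb P^2$ are not collinear. Hence the vectors
$p_\omega$, $\omega\in I_0$, span $\C^3$.

Insert \eqref{eq:total} into the first line of \eqref{eq:first}. This gives
\begin{align}
c+i\zeta\times s_1&=\nabla\alpha\times p+\sigma k(m-1)p,\label{eq:curl}\\
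d+i\zeta\cdot s_1&=-\nabla\alpha\cdot p,\label{eq:div}
\end{align}
where the functions
\[
c=\Curl s_1-\nabla\alpha\times s_1-ikms_2,\qquad
d=\nabla\cdot s_1+\nabla\alpha\cdot s_1
\]
do not depend on $\omega$. Take the dot product of \eqref{eq:curl} with $p$. By
\eqref{eq:pol} the result is $(c-\sigma ks_1)\cdot p=0$. The vectors $p$ span
$\C^3$, so
\[
c=\sigma ks_1 .
\]
Next take the dot product of \eqref{eq:curl} with $\zeta$. We get
$\sigma k\,\zeta\cdot s_1=i\sigma k\,\nabla\alpha\cdot p$, and comparison with
\eqref{eq:div} shows that $d=0$.

Thus $\Curl s_1$ and $\nabla\cdot s_1$ are linear combinations of the
components of $s$, with Lipschitz coefficients. The substitution
\[
(F_1,F_2,\alpha,\beta)\mapsto(F_2,-F_1,\beta,\alpha)
\]
preserves \eqref{eq:first}. It replaces $p$ by $-i\sigma p$ and $s$ by
$(s_2,-s_1)$. So the same conclusion holds for $\Curl s_2$ and
$\nabla\cdot s_2$. Since
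$-\Delta s_j=\Curl\Curl s_j-\nabla(\nabla\cdot s_j)$, the function $s\in X$ is
annihilated by an operator of the form \eqref{eq:P}. Proposition
\ref{prop:estimate}, applied to this operator with $\zeta=0$, gives $s=0$.

Equation \eqref{eq:div} now says that $\nabla\alpha\cdot p_\omega=0$ for all
$\omega\in I_0$. Hence $\nabla\alpha=0$, and so $\alpha=0$. In the same way
$\beta=0$. This proves Theorem \ref{thm:maxwell}. \qed

\section{Appendix}

\subsection{The Carleman estimate}\label{sec:carleman}

Here we prove Proposition \ref{prop:estimate}. We use the standard commutator
argument with a convexified weight, compare \cite{KSU,DKSU}. The details are
included because we need uniformity in both the weight and the spectral
parameter.

\begin{lem}\label{lem:carleman}
Let $P$ be as in \eqref{eq:P}. There is a constant $C$ such that for all
$y\in\R^n$, $z\in\C$ and $w\in X$,
\[
(1+|y|)\|e^{y\cdot x}w\|+\|e^{y\cdot x}\nabla w\|\le C\|e^{y\cdot x}(P-z)w\| .
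\]
\end{lem}

\begin{proof}
By density we may take $w\in C_0^\infty(B,\C^N)$. For $M\ge1$ let
$\phi=y\cdot x+\frac M2|x|^2$ and $v=e^\phi w$. Then
$e^\phi(-\Delta-z)e^{-\phi}=T_++T_-$, where
\[
T_+=-\Delta-|\nabla\phi|^2-\Re z,\qquad
T_-=2\nabla\phi\cdot\nabla+nM-i\Im z .
\]
The operator $T_+$ is symmetric, $T_-$ is antisymmetric, and
$[T_+,T_-]=4M(-\Delta+|\nabla\phi|^2)$. Therefore
\begin{equation}\label{eq:commutator}
\|e^\phi(-\Delta-z)w\|^2\ge([T_+,T_-]v,v)=4M\mathcal N^2,
\end{equation}
where $\mathcal N^2=\|\nabla v\|^2+\||\nabla\phi|v\|^2$. An integration by
parts gives
\[
nM\|v\|^2=\int(\Delta\phi)|v|^2\,dx
=-\int\nabla\phi\cdot\nabla|v|^2\,dx\le\mathcal N^2 .
\]
Also $\|e^\phi\nabla w\|^2\le2\mathcal N^2$. So the lower order terms satisfy
$\|e^\phi(P+\Delta)w\|\le C_0\mathcal N$, with $C_0$ independent of $M$, $y$
and $z$.

Fix $M$ with $2\sqrt M\ge C_0+1$. Then \eqref{eq:commutator} yields
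$\mathcal N\le\|e^\phi(P-z)w\|$. Finally, on $B$ we have
$|y|\le|\nabla\phi|+MR$ and $1\le e^{\phi-y\cdot x}\le e^{MR^2/2}$. The
estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
Apply Lemma \ref{lem:carleman} with $w=e^{i\zeta\cdot x}r$, $y=\Im\zeta$ and
$z=\zeta\cdot\zeta$. This gives
\[
(1+|y|)\|r\|+\|(D+\zeta)r\|\le C\|P_\zeta r\| .
\]
Since $\bar\zeta=\zeta-2iy$, the same bound holds for $\|(D+\bar\zeta)r\|$.
Taking the inner product of $P_\zeta r$ with $r$, we find that
\begin{align*}
(\zeta\cdot\zeta)\|r\|^2={}&\sum_{j=1}^n\big((D_j+\zeta_j)r,(D_j+\bar\zeta_j)r\big)
+\sum_{j=1}^n\big(b_j(D_j+\zeta_j)r,r\big)\\
&+(b_0r,r)-(P_\zeta r,r).
\end{align*}
Every term on the right is at most $C\|P_\zeta r\|^2$ in modulus. As
$|\zeta|^2=\Re(\zeta\cdot\zeta)+2|y|^2$, we obtain
$|\zeta|\|r\|\le C\|P_\zeta r\|$. The gradient bound follows from
$\|\nabla r\|\le\|(D+\zeta)r\|+|\zeta|\|r\|$.
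\end{proof}

\subsection{The maximum principle on analytic sets}

A function on an analytic set is called holomorphic if it is locally the
restriction of a holomorphic function on the ambient manifold. We use the
following standard facts, see \cite{Ch,GR}.
\begin{enumerate}
\item[(a)] The common zero set of any family of holomorphic functions on a
complex manifold is a closed analytic set.
\item[(b)] The irreducible components of a closed analytic set are closed,
analytic and connected, and they form a locally finite family.
\item[(c)] A holomorphic function on an irreducible analytic set is constant if
its modulus attains a maximum.
\end{enumerate}
Applying (c) to the coordinate functions, we see that a closed irreducible
analytic subset of $\C^n$ of positive dimension is unbounded.

\begin{lem}\label{lem:maximum}
Let $t$ be holomorphic on a closed analytic set $Y\subset\C^n$. Suppose that
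there is a finite set $\Sigma\subset\C$ such that every sequence in $Y$ tending
to infinity has a subsequence along which $t$ converges to a point of $\Sigma$.
Then $t$ is constant on each irreducible component of $Y$.
\end{lem}

\begin{proof}
Let $Y_0$ be a component of positive dimension. It is unbounded, so $\Sigma$ is
not empty. The function $h=\prod_{c\in\Sigma}(t-c)$ tends to zero at infinity
on $Y_0$. Hence $|h|$ attains its maximum on $Y_0$, and $h$ is constant by (c).
The constant must be zero. Thus $t$ maps the connected set $Y_0$ into the
finite set $\Sigma$, and so it is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R. Abney and G. Gbur, Objects invisible from multiple directions,
\emph{J. Opt. Soc. Am. A} 43 (2026), 152--159.

\bibitem{BLM} A. Bayliss, Y. Li and C. S. Morawetz, Scattering by a potential
using hyperbolic methods, \emph{Math. Comp.} 52 (1989), 321--338.

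\bibitem{BC} R. Beals and R. R. Coifman, Multidimensional inverse scatterings
and nonlinear partial differential equations, \emph{Proc. Sympos. Pure Math.}
43 (1985), 45--70.

\bibitem{BCN} A.-S. Bonnet-Ben Dhia, L. Chesnel and S. A. Nazarov,
Non-scattering wavenumbers and far field invisibility for a finite set of
incident/scattering directions, \emph{Inverse Problems} 31 (2015), 045006.

\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the
two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008), 19--33.

\bibitem{CV} F. Cakoni and M. S. Vogelius, Transmission eigenvalues and
non-scattering, arXiv:2602.06250.

\bibitem{Ch} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.

\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic
Scattering Theory}, 3rd ed., Springer, 2013.

\bibitem{CP} D. Colton and L. P\"aiv\"arinta, The uniqueness of a solution to
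an inverse scattering problem for electromagnetic waves, \emph{Arch. Rational
Mech. Anal.} 119 (1992), 59--70.

\bibitem{Dev} A. J. Devaney, Nonuniqueness in the inverse scattering problem,
\emph{J. Math. Phys.} 19 (1978), 1526--1531.

\bibitem{DKSU} D. Dos Santos Ferreira, C. E. Kenig, J. Sj\"ostrand and
G. Uhlmann, Determining a magnetic Schr\"odinger operator from partial Cauchy
data, \emph{Comm. Math. Phys.} 271 (2007), 467--488.

\bibitem{ER} G. Eskin and J. Ralston, Inverse scattering problem for the
Schr\"odinger equation with magnetic potential at a fixed energy, \emph{Comm.
Math. Phys.} 173 (1995), 199--224.

\bibitem{GN} P. G. Grinevich and R. G. Novikov, Transparent potentials at fixed
energy in dimension two. Fixed-energy dispersion relations for the fast
decaying potentials, \emph{Comm. Math. Phys.} 174 (1995), 409--446.

\bibitem{GR} R. C. Gunning and H. Rossi, \emph{Analytic Functions of Several
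Complex Variables}, Prentice-Hall, 1965.

\bibitem{HN} G. M. Henkin and R. G. Novikov, The $\ov\partial$-equation in the
multidimensional inverse scattering problem, \emph{Russian Math. Surveys} 42
(1987), no. 3, 109--180.

\bibitem{HG} E. Hurwitz and G. Gbur, Localized $\mathcal{PT}$-symmetric
directionally invisible scatterers, \emph{Phys. Rev. A} 93 (2016), 041803(R).

\bibitem{KSU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on
problem with partial data, \emph{Ann. of Math.} 165 (2007), 567--591.

\bibitem{LM} F. Loran and A. Mostafazadeh, Broadband directional invisibility,
arXiv:2308.03689.

\bibitem{Na} A. I. Nachman, Reconstructions from boundary measurements,
\emph{Ann. of Math.} 128 (1988), 531--576.

\bibitem{NSU} G. Nakamura, Z. Sun and G. Uhlmann, Global identifiability for an
inverse problem for the Schr\"odinger equation in a magnetic field,
\emph{Math. Ann.} 303 (1995), 377--388.

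\bibitem{No} R. G. Novikov, Multidimensional inverse spectral problem for the
equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, \emph{Funct. Anal. Appl.} 22 (1988),
263--272.

\bibitem{OPS} P. Ola, L. P\"aiv\"arinta and E. Somersalo, An inverse boundary
value problem in electrodynamics, \emph{Duke Math. J.} 70 (1993), 617--653.

\bibitem{OS} P. Ola and E. Somersalo, Electromagnetic inverse problems and
generalized Sommerfeld potentials, \emph{SIAM J. Appl. Math.} 56 (1996),
1129--1145.

\bibitem{Ra} A. G. Ramm, Recovery of the potential from fixed-energy scattering
data, \emph{Inverse Problems} 4 (1988), 877--886.

\bibitem{Sun} Z. Sun, An inverse boundary value problem for Schr\"odinger
operators with vector potentials, \emph{Trans. Amer. Math. Soc.} 338 (1993),
953--969.

\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an
inverse boundary value problem, \emph{Ann. of Math.} 125 (1987), 153--169.

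\bibitem{VX} M. S. Vogelius and J. Xiao, Finiteness results concerning
nonscattering wave numbers for incident plane and Herglotz waves, \emph{SIAM J.
Math. Anal.} 53 (2021), 5436--5464.

\end{thebibliography}
\end{document}
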